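# Smith theory for Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime. We prove that the $\mathfrak{sl}_N$ homology over $\mathbb F_p$ of a $p^r$-periodic link has dimension at least that of its quotient, for every $N$ and every colouring by exterior powers. The same holds for annular $\mathfrak{sl}_N$ homology and for the reduced HOMFLY-PT homology of knots. The inequalities come from a localization spectral sequence, whose limit we identify. The main tool is a topological model for $\mathfrak{sl}_N$ homology.

## 1. Results

Links are oriented, and their components may be coloured by exterior powers. A link $\tilde L\subset S^3$ is *$m$-periodic* if it is preserved, with its orientation and colours, by a rotation of order $m$ about an axis disjoint from it. Both $\tilde L$ and its quotient $L$ are annular links. Write $KR_N$ for unreduced $\mathfrak{sl}_N$ homology [KR], $AKR_N$ for its annular version [QR2], and $\overline H$ for reduced HOMFLY-PT homology.

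### Previous work

Zhang [Z] proved a rank inequality for the annular Khovanov homology of 2-periodic links, and conjectured the cascade
$$\dim AKh(\tilde L)\ge \dim Kh(\tilde L)\ge \dim AKh(L)\ge \dim Kh(L).$$
Stoffregen–Zhang [SZ] and Borodzik–Politarczyk–Silvero [BPS] proved it for all prime power periods. Their proofs use the Khovanov homotopy type and concern only $N=2$. For general $N$, Borodzik–Politarczyk–Yozgyur [BPY] constructed a cyclic group action on $KR_N(\tilde L)$.

For symplectic Khovanov homology, rank inequalities are due to Seidel–Smith [SS] for $p=2$ and Bao–Lawson–Mak [BLM] for odd $p$. Alishahi–Hendricks–Mak [AHM] treated $p=2$ for symplectic $\mathfrak{sl}_N$ homology, which is only conjecturally equal to $KR_N$.

To my knowledge, no such inequality was known for $KR_N$ with $N\ge3$, or for $\overline H$, at any prime.

### New results

In the following three theorems the coefficients are $\mathbb F_p$.

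**Theorem A.** *Let $\tilde L$ be $p^r$-periodic with quotient $L$. For every $N$,*
$$\dim KR_N(\tilde L)\ge\dim KR_N(L),\qquad \dim AKR_N(\tilde L)\ge\dim AKR_N(L).$$
*If $p^r\ge N$, then*
$$\dim AKR_N(\tilde L)\ge\dim KR_N(\tilde L)\ge\dim AKR_N(L)\ge\dim KR_N(L).$$

**Theorem B.** *If $\tilde K$ is a $p^r$-periodic knot with quotient $K$, then $\dim\overline H(\tilde K)\ge\dim\overline H(K)$.*

The hypothesis $p^r\ge N$ in Theorem A cannot be dropped. The trefoil is 3-periodic and has $\dim KR_N\le3N$. Its quotient, the closure of $\sigma_1$, has $\dim AKR_N=N^2$.

The correct limit lies between the planar and annular theories. For each $N\times N$ matrix $A$ we define an annular link homology $KR(L;A)$, in which an essential circle is assigned $\mathbb F_p^N$ and a dot acts by $A$. In characteristic zero such evaluations are due to [QRS, GW]. Let $e$ be the nilpotent Jordan block of size $N$. Then $KR(L;e)=KR_N(L)$, and $KR(L;0)$ is the annular theory $AKR_N(L)$.

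**Theorem C.** *Let $\tilde L$ be $p$-periodic with quotient $L$, and let $A=e^q$ with $q\in\{1,p,p^2,\dots\}$. There is an action of the cyclic group $C_p$ on $KR(\tilde L;A)$ and a spectral sequence*
$$E_2=\widehat H^*\big(C_p;KR(\tilde L;A)\big)\ \Longrightarrow\ KR(L;A^p)\otimes\widehat H^*(C_p;\mathbb F_p).$$
*The limit is one copy of $KR(L;A^p)$ in each total degree. The spectral sequence respects the quantum gradings of §2.3, up to an overall shift.*

Theorem C gives $\dim KR(\tilde L;A)\ge\dim KR(L;A^p)$. Applying this $r$ times, starting from $A=e$ or $A=0$, and using Lemma 2.2 below proves Theorem A.

### Method

The Tate cohomology of each resolution can be computed with foams (§2). As in [Z] and [LT], the difficulty is to exclude higher differentials.

To do this, we express $KR_N$ as the compactly supported cohomology of a sheaf on a space of matrices with invariant weighted flags (§§4–5). The eigenvalues and weights are constrained to a branched surface in $\mathbb C^*\times\mathbb R$. The fixed points of the periodic symmetry form a space of the same kind, so classical Smith theory applies (§6).

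The construction was suggested by Laumon's sheaf, by the monodromic model of HOMFLY-PT homology in [BT], and by Smith theory for sheaves [Tr].

Throughout, $k$ is a field. In §2.3, §6 and §7 it is $\mathbb F_p$, and $\widehat H^*$ denotes Tate hypercohomology of $C_p$.

## 2. The homologies $KR(L;A)$

### 2.1. Foams

We use the following standard facts [RW, QR1, ETW].

**(F1)** A closed planar $\mathfrak{gl}_N$ web has a state space. It is free over $k[a_1,\dots,a_N]^{S_N}$, with rank given by the MOY calculus, and foams induce linear maps. A diagram of a coloured link or knotted web gives a complex of webs and foams. Up to grading shifts, isotopies induce local homotopy equivalences. Setting $a_i=0$ gives $KR_N$.

**(F2)** A closed foam $\Phi$ evaluates to
$$\sum_c(-1)^{\sum_i i\chi(\Phi_i)/2+\sum_{i<j}\theta^+_{ij}}\;D(\Phi,c)\prod_{i<j}(a_i-a_j)^{-\chi(\Phi_{ij})/2}.$$
Here $c$ runs over the admissible labellings of facets by subsets of $\{1,\dots,N\}$. The surface $\Phi_i$ consists of the facets containing $i$, and $\Phi_{ij}$ of those containing exactly one of $i,j$. The number $\theta_{ij}^+$ counts the positive circles separating $i$ from $j$ in $\Phi_{ij}$, and $D$ is the product of the decorations. Over a field in which the $a_i$ are distinct, the state space of a web is a sum of lines indexed by its labellings.

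**(F3)** Put $\Pi(t)=\prod(t-a_i)$. A circle of colour $m$ is assigned the $m$-th exterior power of $k[a]^{S_N}[t]/\Pi$. Merging and splitting concentric circles induce the wedge product and antisymmetrization, up to fixed signs.

An *annular web* lies in $\mathbb R^2\setminus0$. It is *upward* if all its edges run counterclockwise. *Annular foams* avoid the axis, and are taken modulo isotopy and relations supported in a ball.

**(F4)** For every upward annular web $\Gamma$ there is an isomorphism $\Gamma\oplus S\cong S'$ given by annular foams, where $S$ and $S'$ are sums of families of concentric upward circles ([QR2]; see also [BPRW, §2]).

The next lemma is the usual passage to ladder webs.

**Lemma 2.1.** *After adding upward circles of colour $N$, any annular web or link diagram is equivalent, up to shift, to an upward knotted web. The equivalence is a sequence of local moves, so it lifts to cyclic covers.*

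*Proof.* Arrange that all crossings and vertices point upward. A crossing with an $N$-coloured strand has a one-term complex, and a crossing of two such strands is a shift of the identity. So we may superimpose a closed $N$-coloured braid with a strand running alongside each downward arc.

A downward strand of colour $m$ beside an upward strand of colour $N$ is isomorphic to the web in which they fuse into an upward edge of colour $N-m$ and then separate. Slide the two new vertices to the cup and cap at the ends of the arc, where they become an upward split and an upward merge. If the arc is closed, the two vertices cancel. ∎

### 2.2. Twisting by a matrix

Let $\mathcal O$ be the coordinate ring of the space of $N\times N$ matrices. Take state spaces over $\mathcal O$, with $\Pi$ the characteristic polynomial.

The matrices that have a cyclic vector form an open set $M^{\rm reg}$, whose complement has codimension at least 2. It is covered by the affine open sets $U_v$, for $v\in\mathcal O^N$, on which $v$ is cyclic. On $U_v\cap U_{v'}$ we have $v'=f(A)v$ for a unique unit $f$ modulo $\Pi$.

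For an annular web $\Gamma$, choose a ray from the origin. Decorate each edge that meets the ray by $\prod f(t)^{\pm1}$, where the product is over the variables of the edge and the sign records its direction. Call this operator $\gamma_f$.

On the line of a labelling, $\gamma_f$ acts by $\prod_if(a_i)^{w_i}$, where $w_i$ is the winding number of the curve labelled $i$. State spaces are free, so identities may be checked at the generic point. Hence $\gamma_f$ is independent of choices and multiplicative in $f$. It commutes with annular foams, since these preserve the $w_i$.

The operators $\gamma_f$ therefore glue the state spaces over the $U_v$ into a vector bundle on $M^{\rm reg}$. Let $\mathcal Z(\Gamma)$ be its $\mathcal O$-module of global sections.

For upward circles of colours $m_1,m_2,\dots$, the maps $u\mapsto u(A)v$ identify this bundle with the trivial bundle $\bigotimes\Lambda^{m_j}k^N$. By the codimension bound, $\mathcal Z=\bigotimes\Lambda^{m_j}\mathcal O^N$. Adding a circle of colour $N$ does not change $\mathcal Z$. So by (F4) and Lemma 2.1, every $\mathcal Z(\Gamma)$ is finitely generated and projective.

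Define $Z_A(\Gamma)$ to be the fibre of $\mathcal Z(\Gamma)$ at $A$. Define $KR(L;A)$ by applying $Z_A$ to the complex of $L$ and taking homology. It is an annular link invariant by (F1). Since $e\in M^{\rm reg}$, the functor $Z_e$ is the ordinary state space.

**Lemma 2.2.** *If $A$ is nilpotent, then $\dim KR(L;0)\ge\dim KR(L;A)\ge\dim KR(L;e)$.*

*Proof.* The dimension is upper semicontinuous in $A$ and invariant under conjugation. The matrix $0$ lies in the closure of the conjugacy class of $A$, and $A$ lies in the closure of the class of $e$. ∎

### 2.3. Tate cohomology of a periodic web

Let $k=\mathbb F_p$. A tilde denotes the preimage in the $p$-fold cover of the annulus. Rotation gives an action of $C_p$ on $Z_A(\tilde\Gamma)$.

**Proposition 2.3.** *For upward webs $\Gamma$ and all $s$, there are isomorphisms*
$$\widehat H^s\big(Z_A(\tilde\Gamma)\big)\cong Z_{A^p}(\Gamma)$$
*under which $\tilde\Phi$ corresponds to $\Phi$ for every annular foam $\Phi$.*

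*Proof.* Suppose that the foams $\Phi_i$ agree outside a ball. Insert the combination $\sum c_i\Phi_i$ into all $p$ lifts of the ball and expand. The result is $\sum c_i\tilde\Phi_i$ plus a sum of free $C_p$-orbits of foams, and such orbit sums act by zero on Tate cohomology. So the left side respects local relations and is an additive functor of $\Gamma$.

By (F4), it suffices to identify the two functors on the full subcategory of concentric circles. There the rotation acts trivially, and both sides are $\bigotimes\Lambda^{m_j}k^N$. We must show that
$$Z_A(\tilde\Phi)=Z_{A^p}(\Phi).$$
Merges and splits are their own lifts. By (F3) they act by surjections and injections that do not depend on $A$. We may therefore assume that all boundary circles have colour 1.

The identity is polynomial in $A$, so we may extend scalars and assume that $A$ has distinct eigenvalues $a_i$, with eigenvectors $v_i$. Use the cyclic vector $\sum v_i$ for both $A$ and $A^p$. In the basis of tensor products of the $v_i$, a matrix entry of $Z_A(\Phi)$ is the sum in (F2), taken over the labellings that extend the two boundary labellings. Indeed, the contribution of the capping discs cancels against the normalization of the dual basis. Call this entry $m_\Phi(a)\in\mathbb F_p(a_1,\dots,a_N)$.

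In $m_{\tilde\Phi}(a)$, the labellings that are not $C_p$-invariant cancel in orbits of size $p$. The invariant labellings are lifts. Lifting multiplies Euler characteristics by $p$ and raises $D$ to the $p$-th power. For odd $p$ it preserves the parity of $\theta_{ij}^+$, since a circle lifts to one or $p$ circles. For $p=2$ signs do not matter. Hence
$$m_{\tilde\Phi}(a)=m_\Phi(a)^p=m_\Phi(a_1^p,\dots,a_N^p).\qquad∎$$

Starting from the quantum grading on $Z_e$, the proposition gives a grading on $Z_{e^q}$ for each power $q$ of $p$. Concentric circles have their usual planar grading, and a formal shift by $j$ counts as $qj$. For $N=p=2$ and large $q$, Theorem C then gives Zhang's rule $(j,k)\mapsto(2j-k,k)$.

## 3. A criterion for recognizing $\mathfrak{sl}_N$ homology

Fix $n$. Put $R=k[x_1^{\pm1},\dots,x_n^{\pm1}]$, $t_i=1+x_i$ and $\alpha_i=t_i-t_{i+1}$. Let $\mathcal S$ be the category of $R$-bimodules generated by $\mathbf 1=R$ and $T_i=R\otimes_{R^{s_i}}R$ under tensor products, finite sums and summands. We write tensor products by juxtaposition. For $J\subset\{1,\dots,n-1\}$, let $s_J$, $T_J$ and $\alpha_J$ be the products over $J$ in increasing order.

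Maps of singular Bott–Samelson bimodules over $k[t_1,\dots,t_n]$ are represented by foams [BPRW, §2]. For nilpotent $A$ the dots $t_i$ act nilpotently, so the $x_i$ act invertibly. Thus annular closure defines a functor $Z_A$ on $\mathcal S$.

A *cyclic structure* on an additive functor $Z$ is a natural isomorphism $\tau_{W,W'}:Z(WW')\to Z(W'W)$ such that
$$\tau_{W',W}\,\tau_{W,W'}=1,\qquad \tau_{WW',W''}=\tau_{W',W''W}\,\tau_{W,W'W''}.$$
Rotation of foams gives cyclic structures on $Z_A$ and on $\operatorname{Hom}(\mathbf 1,-)$.

We use the following consequence of [GP, Theorem 3.2.9].

**(W)** Braid relations and cyclic rotations transform every word in the $s_i$ into some $s_J$ or into a word containing some $s_is_i$.

**Lemma 3.1.** *Suppose that a class of objects of $\mathcal S$ contains all $T_J$ and is closed under isomorphisms, sums, summands and $WW'\mapsto W'W$. Then it is all of $\mathcal S$.*

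*Proof.* Induct on word length. Use (W), the commutation of distant $T_i$, and the isomorphisms $T_iT_i\cong T_i^{\oplus2}$ and $T_iT_{i+1}T_i\oplus T_{i+1}\cong T_{i+1}T_iT_{i+1}\oplus T_i$. ∎

We also need the Hochschild homology of $T_J$. Write $t,t'$ for the left and right variables. Put $\sigma_i=t_1+\dots+t_i$ and $\delta_i=\sigma_i-\sigma_i'$. Eliminating the internal variables presents $T_J$ as the complete intersection
$$T_J=(R\otimes R)\big/\big(\delta_i\ \ (i\notin J),\quad (t_i'-t_{i+1})\,\delta_i\ \ (i\in J)\big),\qquad 1\le i\le n.$$
All $n$ equations vanish on the diagonal. By the Koszul resolution, $HH_*(T_J)$ is an exterior algebra over $R$ on generators $\theta_i$. The multiplication map $T_J\to\mathbf 1$ embeds it in $HH_*(R)=\Omega_R^*$ by
$$\theta_i\mapsto d\sigma_i\ \ (i\notin J),\qquad \theta_i\mapsto\alpha_i\,d\sigma_i\ \ (i\in J).\tag{1}$$
Since $HH_n\cong\operatorname{Hom}(\mathbf 1,-)$, we obtain
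$$\operatorname{Hom}(\mathbf 1,T_J)\xrightarrow{\ \cong\ }\alpha_JR\subset R.\tag{2}$$

**Lemma 3.2.** *Any two cyclic structures on $\operatorname{Hom}(\mathbf 1,-)$ are conjugate under multiplication by a monomial in the $x_i$.*

*Proof.* The category $\mathcal S$ has duals. By Yoneda's lemma, $\tau'_{W,W'}=\tau_{W,W'}\circ(u_W\otimes1)$ for a natural automorphism $u$ of the identity functor. The axioms give $u_{WW'}=u_W\otimes u_{W'}$, and hence $u_{\mathbf 1}=1$.

The ring $T_i$ embeds in $R\times R$ by $f\otimes g\mapsto(fg,f\,s_ig)$, and the two coordinates agree modulo $\alpha_i$. By naturality for $T_i\to\mathbf 1$, the automorphism $u_{T_i}$ is multiplication by $(1,f)$, where $f$ is a unit congruent to 1 modulo $\alpha_i$. Thus $f=(x_i/x_{i+1})^{m_i}$ for some integer $m_i$.

Choose a monomial $\lambda$ with $\lambda/s_i\lambda=(x_i/x_{i+1})^{m_i}$ for all $i$. Then $u(w)=\lambda w\lambda^{-1}$ on each $T_i$, and hence on every object. Naturality of $\tau$ now gives $\tau'=\lambda^{-1}\tau\lambda$. ∎

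**Proposition 3.3.** *Let $Z$ be a cyclic functor from $\mathcal S$ to graded vector spaces. Let $\eta:\operatorname{Hom}(\mathbf 1,-)\to Z^0$ be a natural transformation that is cyclic for some cyclic structure on its source. Assume that:*

1. *$\eta$ identifies $Z(\mathbf 1)$ with $\bar R=R/(t_1^N,\dots,t_n^N)$;*
2. *each $Z(T_J)$ lies in degree $0$ and has dimension $N^{n-|J|}(N-1)^{|J|}$.*

*Then $Z$ is concentrated in degree $0$, and $Z\cong Z_e$ as cyclic functors.*

*Proof.* The lexicographic leading term of $\alpha_J$ is $\prod_{i\in J}t_i$. Hence $\dim\alpha_J\bar R\ge N^{n-|J|}(N-1)^{|J|}$. By (2), the composite
$$\operatorname{Hom}(\mathbf 1,T_J)\to Z(T_J)\to\bar R$$
has image $\alpha_J\bar R$. So the first map is onto and the second is injective. In particular, the kernel of $\eta$ on $T_J$ does not depend on $Z$.

The functor $Z_e$ satisfies the hypotheses. Its map $\eta$ caps off $n$ concentric circles by discs, and its dimensions follow from the MOY calculus.

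By Lemma 3.2, we may assume that the maps $\eta$ for $Z$ and $Z_e$ are cyclic for the same structure. Consider the objects $W$ for which $Z(W)$ lies in degree 0 and the two maps $\eta$ are onto with the same kernel. By Lemma 3.1, every object has this property. ∎

## 4. Sheaves and weighted flags

### 4.1. The monodromic Hecke category

Let $G=GL_n(\mathbb C)$. Let $B\supset U$ be the upper triangular and unipotent upper triangular subgroups, and put $b=\dim_{\mathbb C}B$. Write $|w|$ for the length of $w\in S_n$.

We use bounded complexes of sheaves of $k$-vector spaces, with stalks of arbitrary dimension. All sheaf functors are derived. Put
$$F\star F'=\operatorname{mult}_!(F\boxtimes F'),\qquad F*F'=(F\star F')[2b].$$
The *free local system* on a connected manifold is the $!$-pushforward of $k$ from its universal cover. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the free local system on $BwB$, shifted by $[\,|w|\,]$. We abbreviate the subscripts $s_i$ and $s_J$ to $i$ and $J$. Let $\mathcal H$ be the full triangulated subcategory generated by the $\Delta_w$.

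**Theorem** (Taylor [Ta]; see also [EE, Theorem 6.28]). *There is a monoidal triangulated equivalence $K^b(\mathcal S)\simeq(\mathcal H,*)$. The unit is the free local system on $B$, on which $R$ acts by deck transformations. There are triangles*
$$\Delta_i\to T_i\to\mathbf 1,\qquad \mathbf 1\to T_i\to\nabla_i,\tag{3}$$
*and the first is classified by a generator of $\operatorname{Hom}(\mathbf 1,\Delta_i[1])=R/\alpha_i$.*

We have pulled Taylor's sheaves back from $G/U$ and shifted them by $[-n]$. The usual relations also hold [Ta]:

- $\Delta_v*\Delta_w\cong\Delta_{vw}$ and $\nabla_v*\nabla_w\cong\nabla_{vw}$ when lengths add;
- $\Delta_i$ and $\nabla_i$ are mutually inverse, and $T_i*\Delta_i\cong T_i$;
- $\operatorname{Hom}^*(\mathbf 1,\nabla_w)=0$ for $w\neq1$.

If $s_iv=vs_j$ and this element is longer than $v$, then
$$T_i*\Delta_v\cong\Delta_v*T_j.\tag{4}$$
Indeed, conjugation by $\Delta_v$ carries $\Delta_j$ to $\Delta_i$, and carries a generating extension class to a generating extension class.

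**Lemma 4.1.** *There is a finite-dimensional locally compact space $S_i$ and a map $f:S_i\to G$ with $T_i\cong f_!k[2b]$.*

*Proof.* Let $\tilde B$ be the universal cover of $B$. Let $u_i(c)$ be the elementary matrix with entry $c$ in position $(i+1,i)$. Take
$$S_i=\tilde B\times[0,\infty)\times\tilde B,\qquad f(g,c,g')=g\,u_i(c)\,g'.$$
The part $c=0$ contributes $\mathbf 1*\mathbf 1=\mathbf 1$. The part $c>0$ fibres over the universal cover of $Bs_iB$ with fibre $\mathbb R^{2b-1}$, so it contributes $\Delta_i$. We obtain a triangle $\Delta_i\to f_!k[2b]\to\mathbf 1$, with some class $\xi\in R/\alpha_i$.

Tensor with the free local system on $B\cup Bs_iB$ and apply $R\Gamma_c[2b]$. This sends $\mathbf 1$ to $R/\alpha_i$. It kills $f_!k$, because $H_c^*([0,\infty))=0$. So $\xi$ is a unit, and the triangle is isomorphic to the first one in (3). ∎

### 4.2. The functors $Z_E$

A *weighted flag* $\varphi$ is a partial flag in $\mathbb C^n$ with strictly increasing real weights on its successive quotients. We topologize weighted flags as a quotient of $G/B\times\{h_1\le\dots\le h_n\}$. The quotient map is proper, and the quotient is homeomorphic to the space of Hermitian matrices.

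Put $\Sigma=\mathbb C^*\times\mathbb R$. If $g\in G$ preserves $\varphi$, pair the eigenvalues of $g$ on each successive quotient with the weight of that quotient. This defines a continuous map
$$(g,\varphi)\mapsto\operatorname{sp}(g,\varphi)\in\operatorname{Sym}^n\Sigma.$$
For a locally closed set $E\subset\Sigma$, define
$$Y_E^{(m)}=\{(g_1,\dots,g_m,\varphi):\ g_1\cdots g_m\text{ preserves }\varphi,\ \ \operatorname{sp}(g_1\cdots g_m,\varphi)\in\operatorname{Sym}^nE\},$$
$$Z_E(F_1,\dots,F_m)=R\Gamma_c\big(Y_E^{(m)};F_1\boxtimes\dots\boxtimes F_m\big)[2mb].$$
Write $Y_E=Y_E^{(1)}$. A subset of $\mathbb C^*$ is regarded as a subset of $\Sigma$ at height 0.

By base change, $Z_E(F_1,\dots,F_m)=Z_E(F_1*\dots*F_m)$. The homeomorphism
$$\tau(g_1,\dots,g_m,\varphi)=(g_2,\dots,g_m,g_1,\ g_1^{-1}\varphi)$$
satisfies $\tau^m=1$ and gives $Z_E$ a cyclic structure. An open inclusion $E_1\subset E_2$ induces a cyclic transformation $Z_{E_1}\to Z_{E_2}$.

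Multiplying first coordinates gives a map $\operatorname{Sym}^m\Sigma\to\mathbb C^*$. Let $\mathcal R$ be the pullback of the free local system under this map. Its stalk is $k[y^{\pm1}]$.

**Lemma 4.2.** *Let the cycles of $s_J$ be blocks of sizes $n_1,\dots,n_\ell$. Then*
$$Z_E(\Delta_J)\cong\bigotimes_{j=1}^{\ell}R\Gamma_c(\operatorname{Sym}^{n_j}E;\mathcal R)[n_j+1].$$
*This is natural for open inclusions, and $x_i$ acts as the variable $y$ of its block.*

*Proof.* The set $Bs_JB$ consists of the block upper triangular matrices whose diagonal blocks are Hessenberg with nonzero subdiagonal entries. In each block the first basis vector is cyclic. So the block is conjugate to a companion matrix by a unique upper triangular matrix fixing that vector.

Conjugation therefore gives $Bs_JB\cong B'\times\mathcal C$. Here $B'$ is the group of these block diagonal conjugating matrices, and $\mathcal C$ consists of the matrices whose diagonal blocks are companion matrices. Let $U_J$ be the block unipotent group, of dimension $d$. Then
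$$\mathcal C\cong U_J\times\prod_j\operatorname{Sym}^{n_j}\mathbb C^*,\qquad \dim B'=b-d-\ell.$$
Let $Y\subset Y_\Sigma$ be the part over $\mathcal C$. Integrating over the universal cover of $B'$ gives
$$Z_E(\Delta_J)=R\Gamma_c\big(Y\cap Y_E;\mathcal R^{\boxtimes\ell}\big)[n+\ell+2d].$$

Put $Q=\big(\prod_j\operatorname{Sym}^{n_j}\mathbb C^*\big)\times\operatorname{Sym}^n\Sigma$. There are evident maps
$$\pi:Y\to Q,\qquad \nu:\prod_j\operatorname{Sym}^{n_j}\Sigma\to Q,$$
and $\nu$ is finite. By base change and the projection formula, it suffices to prove
$$\pi_!k[2d]\cong\nu_*k.\tag{5}$$

Stratify $Y$ by the matrix $a=(a_{ij})$, where $a_{ij}$ is the dimension of the $i$-th quotient of the flag induced by $\varphi$ on the $j$-th block. Invariant subspaces of a companion matrix correspond to divisors of its characteristic polynomial. So the stratum maps to $C_a\times M_a$, where $C_a$ is the open cone of strictly increasing weights and $M_a=\prod_{i,j}\operatorname{Sym}^{a_{ij}}\mathbb C^*$.

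This map is a bundle of complex affine spaces of dimension $d$. Indeed, the flags that induce given flags on the blocks form an orbit $U_J/U_\varphi$. The matrices with given diagonal blocks that preserve $\varphi$ form a torsor under the stabilizer $U_\varphi$.

The same spaces $C_a\times M_a$ stratify the source of $\nu$. Hence both sides of (5) are sheaves in degree 0, with finite filtrations whose graded pieces are
$$\nu_{a*}(k_{C_a}\boxtimes k_{M_a}),\qquad \nu_a:\overline{C_a}\times M_a\to Q\ \text{ finite}.$$

Let $D\subset Q$ be the locus where two of the $n$ eigenvalues coincide. Its preimage under $\nu_a$ is the product of $\overline{C_a}$ with a proper algebraic subset of the smooth connected variety $M_a$. So the local cohomology sheaves along $D$ vanish in degrees 0 and 1 for each graded piece, and hence for both sides of (5). Each side is therefore the underived direct image of its restriction to $Q\setminus D$.

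Over $Q\setminus D$, an invariant weighted flag is just a weight for each eigenvalue. There $\pi$ is the composite of $\nu$ with a trivial $U_J$-bundle. This proves (5). ∎

### 4.3. A vanishing theorem

**Proposition 4.3.** *Let $E$ be locally closed and semialgebraic, with finite fibres over $\mathbb C^*$. Then $Z_E(W)$ lies in degrees $\le0$ for all $W\in\mathcal S$.*

*Proof.* We may assume that $W$ is a product of the $T_i$. Choose a finite semialgebraic stratification of $\mathbb C^*$ by cells, such that over each cell $E$ is a disjoint union of graphs of continuous functions. List all the graphs so that those over the same cell appear in order of increasing height. Let $C_1,C_2,\dots$ be their projections to $\mathbb C^*$.

Stratify $Y_E$ by the numbers $\mu_j$ of points of $\operatorname{sp}$ on the $j$-th graph. The function $\sum\mu_j\dim C_j$ filters $Y_E$ by closed sets, and each layer is a topological disjoint union of strata $Y^\mu$.

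*Step 1. The complex $R\Gamma_c(Y^\mu;W)[2b]$ is an iterated extension of complexes $\bigotimes_jZ_{C_j}(W_j)$, where $W_j$ is a product of $T_i$'s for $GL_{\mu_j}$.*

Let $P\supset B$ be the parabolic subgroup of type $\mu$. Let $\Theta\subset P$ be the set on which the $j$-th diagonal block has all its eigenvalues in $C_j$, for each $j$. Decomposing $\mathbb C^n$ according to the cells that contain the eigenvalues gives
$$Y^\mu\cong\{(g,xP)\in G\times G/P:\ x^{-1}gx\in\Theta\}.$$

Stratify this by the Schubert cells $BvP/P$, with $v$ minimal in $vS_\mu$. The sheaf $W$ is constant along $U\times U$-orbits. So the cell of $v$ contributes $R\Gamma_c(v\Theta v^{-1};W)[-2|v|]$.

Put $U'=U\cap v^{-1}U^-v$, where $U^-$ is the lower unipotent group. Then $W*\Delta_v=W\star k_{vU'}[\,|v|\,]$. By minimality, $U'$ lies in the unipotent radical of $P$, so $\Theta U'=\Theta$. The contribution of the cell is therefore
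$$R\Gamma_c(v\Theta;\,W*\Delta_v)[-|v|].\tag{6}$$

We claim that $W*\Delta_v$ is an iterated extension of objects $\Delta_{v'}*W'$, where $v'$ is minimal and $W'$ is a product of $T_j$'s with $s_j\in S_\mu$. Induct on the length of $W$, adding a letter $T_i$ on the left. If $s_iv'$ is minimal, then $T_i*\Delta_{v'}$ is an extension of $\Delta_{v'}$ and $\Delta_{s_iv'}$. Otherwise $s_iv'=v's_j$ with $s_j\in S_\mu$, and (4) applies.

The sheaf $\Delta_{v'}*W'$ vanishes outside $Bv'P$. Its restriction to $v'P$ is the translate of $W'[\,|v'|\,]$. Thus (6) is an iterated extension of complexes $R\Gamma_c(\Theta;W')$. Finally, $W'$ is pulled back from an external product on the Levi quotient of $P$, so $R\Gamma_c(\Theta;W')[2b]=\bigotimes_jZ_{C_j}(W_j)$.

*Step 2. If $C$ is a cell of dimension at most 1 and $n\ge1$, then $Z_C(W)$ lies in degrees $\le-1$.*

The bound holds for each $\Delta_J$ by Lemma 4.2, since $\dim\operatorname{Sym}^mC\le m$. By (3), $T_J$ is an iterated extension of the $\Delta_{J'}$ with $J'\subset J$, so the bound holds for $T_J$. Now apply Lemma 3.1.

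*Step 3. If $C$ is a 2-cell, then $Z_C(W)$ lies in degrees $\le0$.*

Induct on $n$. The functor $Z_{\mathbb C^*}=R\Gamma_c(G;-)[2b]$ takes convolution to tensor product. It sends $\mathbf 1$ to $k$, and it kills $T_i$ by the proof of Lemma 4.1. So $Z_{\mathbb C^*}(W)$ lies in degree 0.

Apply Step 1 with $E=\mathbb C^*$. Consider the closed subset of $G$ where some eigenvalue lies outside the 2-cells. By Step 2 and induction, it contributes only in degrees $\le-1$. By the long exact sequence, its open complement contributes only in degrees $\le0$. The complex $Z_C(W)$ is a direct summand of that contribution.

The three steps together prove the proposition. ∎

## 5. A topological model for $\mathfrak{sl}_N$ homology

Let $\Omega\subset\mathbb C^*$ be a small open disc about 1. Then $Y_\Omega$ is an open neighbourhood of the identity in $G$. By adjunction, $R\operatorname{Hom}(\mathbf 1,F)$ is the costalk of $F$ at the identity, shifted by $[2b]$. This gives a natural map
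$$R\operatorname{Hom}(\mathbf 1,F)\to Z_\Omega(F).\tag{7}$$

**Lemma 5.1.** *The map (7) is an isomorphism for all $F\in\mathcal H$.*

*Proof.* For $F=\mathbf 1$ this holds because $B\cap Y_\Omega$ is an open cell in $B$.

By Lemma 4.2, $Z_\Omega(\Delta_J)$ is $R/(\alpha_i:i\in J)$, placed in degree $|J|$. Together with Proposition 4.3, this shows that $Z_\Omega(T_J)$ lies in degree 0 and injects into $Z_\Omega(\mathbf 1)=R$.

By (3), $Z_\Omega(T_i)$ is the kernel of an $R$-linear surjection $R\to R/\alpha_i$, so it equals $\alpha_iR$. Hence
$$Z_\Omega(T_J)\subset\bigcap_{i\in J}\alpha_iR=\alpha_JR.$$
By (2), the map (7) is an isomorphism on every $T_J$. By (3), it is then an isomorphism on every $\nabla_J$. So $Z_\Omega(\nabla_J)=0$ for $J\ne\emptyset$.

We show that $Z_\Omega(\nabla_w)=0$ for all $w\ne1$, by induction on $|w|$. Apply (W) to a reduced word for $w$. If every word encountered is reduced, we reach some $s_J\ne1$ and are done.

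Otherwise, at the first non-reduced word we obtain
$$Z_\Omega(\nabla_w)\cong Z_\Omega(\nabla_v*\nabla_i*\nabla_i),\qquad |v|=|w|-2,\quad |vs_i|=|w|-1.$$
Here $v$ is conjugate to $w$, so $v\ne1$. By (3), $\nabla_i*\nabla_i$ lies in the triangulated subcategory generated by $\mathbf 1$ and $\nabla_i$. The induction hypothesis for $v$ and $vs_i$ gives the vanishing.

Thus (7) is an isomorphism on every $\nabla_w$, and these objects generate $\mathcal H$. ∎

Call $E\subset\Sigma$ *admissible* if it satisfies the hypotheses of Proposition 4.3 and is a finite disjoint union of open discs, each open in $E$, and open arcs, each closed in $E$.

Suppose that $E$ is admissible, and filter $\operatorname{Sym}^mE$ by the number $j$ of points on the arcs. We have $\operatorname{Sym}^a\mathbb R^2\cong\mathbb R^{2a}$, and $H_c^*(\operatorname{Sym}^a\mathbb R)=0$ for $a\ge2$. So the $j$-th layer has compactly supported cohomology only in degree $2m-j$. Consequently,
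$$R\Gamma_c(\operatorname{Sym}^mE;\mathcal R)\ \text{ is a complex of free }k[y^{\pm1}]\text{-modules in degrees }m,\dots,2m.\tag{8}$$

Say that an admissible set $E$ *models* a nilpotent matrix $A$ if, for every $n$, the functor $Z_E$ on $\mathcal S$ is concentrated in degree 0 and is cyclically isomorphic to $Z_A$.

**Theorem 5.2.** *For every $N$ there is an admissible set $E$ that models $e$, over every field.*

*Proof.* For each subset $I\subset\{1,\dots,N\}$, draw a polygonal path in $\mathbb C^*$ from 1 to 2 with winding number $|I|$. Let all $2^N$ paths share their final segment, and let them otherwise be in general position. Regard them as the legs of an immersed star-shaped tree, and thicken the tree to an immersed open disc.

Lift the disc to a piecewise linear embedding in $\Sigma$, at height 0 near its centre. Over the final segment, stack the legs above one another, with heights that converge to a common value at the end. The ends of all the legs then coincide in a single open arc. Let $E$ be the union of the disc and this arc. It is admissible, and it contains $\Omega$ as an open subset.

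For this $E$, the complex (8) has rank one in degrees $2m-1$ and $2m$ and vanishes otherwise. Its differential is a sum over the ways in which a point on the arc can move into a leg. All legs meet the arc from the same side. So, up to a unit, the differential is
$$\sum_Iy^{|I|}=(1+y)^N.$$

By Lemma 4.2, $Z_E(\Delta_J)$ lies in degree $|J|$ and has dimension $N^{n-|J|}$. Moreover $Z_\Omega(\mathbf 1)\to Z_E(\mathbf 1)$ is the quotient map $R\to\bar R$.

It follows that $Z_E(T_J)$ lies in degrees $\ge0$, and hence in degree 0 by Proposition 4.3. Its dimension is its Euler characteristic,
$$\sum_{J'\subset J}(-1)^{|J'|}N^{n-|J'|}=N^{n-|J|}(N-1)^{|J|}.$$
Lemma 5.1 transports the cyclic structure of $Z_\Omega$ to $\operatorname{Hom}(\mathbf 1,-)$. Now apply Proposition 3.3 to $Z_\Omega\to Z_E$. ∎

In particular, let $F_\beta\in\mathcal H$ correspond to the Rouquier complex of a braid $\beta$. Then, up to a shift of homological degree,
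$$KR_N(\hat\beta;k)\cong H_c^*(Y_E;F_\beta).$$
This model does not display the quantum grading. In the next section we recover that grading from the foam complex.

## 6. Localization

Now let $k=\mathbb F_p$. We use two classical facts.

**Localization** [Bo, Tr]. Let $C_p$ act on a finite-dimensional locally compact Hausdorff space $Y$, and let $F$ be a bounded equivariant complex of sheaves. Then $R\Gamma_c(Y;F)\to R\Gamma_c(Y^{C_p};F)$ is an isomorphism on Tate cohomology. No finiteness of stalks is needed. On the free locus, equivariant compactly supported cohomology is computed on the quotient and is therefore bounded, so Tate cohomology vanishes there.

**Tensor powers.** For a vector space $D$, the map $v\mapsto v^{\otimes p}$ gives a natural isomorphism $D\cong\widehat H^0(D^{\otimes p})$. For a bounded complex $D$, each group $\widehat H^s(D^{\otimes p})$ is isomorphic to the total cohomology of $D$. Both statements follow by choosing a basis of the cohomology.

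For $E\subset\Sigma$, put
$$E'=\{(z,h):(z^p,h)\in E\}.$$
If $E$ is admissible, so is $E'$.

A fixed point of $\tau$ on $Y_E^{(p)}$ has the form $(g,\dots,g,\varphi)$, where $g\varphi=\varphi$ and $\operatorname{sp}(g^p,\varphi)\in\operatorname{Sym}^nE$. So the fixed set is $Y_{E'}$. This is also the fixed set of the cyclic permutation of $(Y_{E'})^p$. Hence both restriction maps
$$Z_E(F,\dots,F)\ \longrightarrow\ R\Gamma_c(Y_{E'};F^{\otimes p})[2pb]\ \longleftarrow\ Z_{E'}(F)^{\otimes p}\tag{9}$$
are isomorphisms on Tate cohomology. They are natural in $F$.

**Proposition 6.1.** *If $E$ models $A$, then $E'$ models $A^p$.*

*Proof.* We check the three requirements in turn.

*Concentration in degree 0.* Since $E$ models $A$, the complex $Z_E(F)$ has finite-dimensional cohomology for every $F\in\mathcal H$. By (9), so does $Z_{E'}(F)$. By Lemma 4.2, $H_c^*(\operatorname{Sym}^mE';\mathcal R)$ is finite-dimensional for every $m\geq 1$.

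By (8), its lowest possible group $H_c^m$ is a submodule of a free $k[y^{\pm1}]$-module. Being finite-dimensional, it vanishes. So $Z_{E'}(\Delta_J)$, and therefore $Z_{E'}(T_J)$, lies in degrees $\ge0$. Lemma 3.1 and Proposition 4.3 now show that $Z_{E'}(W)$ lies in degree 0 for all $W\in\mathcal S$.

*The isomorphism.* By (9) and Proposition 2.3, there are natural isomorphisms
$$Z_{E'}(W)\cong\widehat H^0\big(Z_{E'}(W)^{\otimes p}\big)\cong\widehat H^0\big(Z_A(W^p)\big)\cong Z_{A^p}(W).$$

*Compatibility with rotation.* It suffices to check $\tau_{W,W'}$ for $W=T_i$. Under Proposition 2.3, this map on $Z_{A^p}$ is induced by the one-step rotation of $Z_E(W,W',\dots,W,W')$.

The fixed set of $C_p=\langle\tau^2\rangle$ on $Y_E^{(2p)}$ is $Y_{E'}^{(2)}$, and there the one-step rotation restricts to $\tau$. On the coefficient sheaf $W^{\otimes p}\boxtimes W'^{\otimes p}$, it differs from the $p$-th tensor power of $\tau$ by a cyclic permutation $\kappa$ of the factors $W$ alone. We must show that $\kappa$ acts trivially on Tate cohomology.

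By Lemma 4.1, $W^{\otimes p}$ is an even shift of the $!$-pushforward of the constant sheaf on $S_i\times_G\dots\times_GS_i$. The map $\kappa$ permutes these factors. By localization, Tate cohomology is unchanged if we restrict to the diagonal $S_i$. There $\kappa$ is the identity. ∎

For a bounded complex $(X,d)$ in $\mathcal S$, the group $C_p$ acts on $Z_A(X^p)$ by rotation, with Koszul signs. Filtering by homological degree gives a spectral sequence that converges to its Tate cohomology.

The terms $X^{i_1}\cdots X^{i_p}$ whose indices are not all equal are permuted freely. So, by Proposition 2.3,
$$E_1^{pi,s}=Z_{A^p}(X^i),\qquad E_1^{m,s}=0\ \text{ if }p\nmid m.\tag{10}$$

**Proposition 6.2.** *Suppose that some $E$ models $A$. Then all differentials in (10) vanish except $d_p$. In each bidegree, $d_p$ is a nonzero scalar multiple of $Z_{A^p}(d)$.*

*Proof.* Represent $X$ by a finitely filtered complex of sheaves $F$ with graded pieces $X^i[-i]$. This is possible by applying the equivalence of §4.1 to the stupid truncations of $X$ and taking mapping cylinders.

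Then (9) consists of filtered maps. Localization applies to each graded piece, so these maps induce isomorphisms of spectral sequences from $E_1$ on.

We use the following observation. Suppose that the $m$-th graded piece of a finitely filtered complex of modules has cohomology only in degree $m$, for every $m$. Then the complex is filtered quasi-isomorphic to its $E_1$ complex with the stupid filtration. Indeed, the subcomplex whose degree $m$ part is $\{x\in\mathrm{Fil}^m:dx\in\mathrm{Fil}^{m+1}\}$ maps to both by filtered quasi-isomorphisms.

Since $E$ models $A$, the observation identifies the left side of (9) with $Z_A(X^p)$, as a filtered complex of $k[C_p]$-modules. By Proposition 6.1, it identifies the right side with $D^{\otimes p}$, where $D=Z_{A^p}(X)$.

The complex $D$ is a direct sum of one-term complexes $k$ and two-term complexes $k\xrightarrow{1}k$. Mixed tensor products are permuted freely and contribute nothing. A one-term summand supports no differential. The $p$-th power of a two-term summand is acyclic, and its $E_1$ page has just two nonzero columns, at distance $p$. So there $d_p$ is an isomorphism. ∎

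**Proof of Theorem C.** By Theorem 5.2 and Proposition 6.1, every matrix $A=e^q$ in the statement has a model.

By Lemma 2.1, we may replace $L$ by the closure of an upward knotted web. Let $X$ be its complex of singular Bott–Samelson bimodules. Up to shifts, $Z_A(X^p)$ computes $KR(\tilde L;A)$, and $Z_{A^p}(X)$ computes $KR(L;A^p)$.

Split all boundary edges of $X$ into edges of colour 1. This gives a complex $X'$ in $\mathcal S$. Splitting and then merging is isomorphic to tensoring with a nonzero vector space $M$. Hence, equivariantly,
$$Z_A(X'^{\,p})\cong Z_A(X^p)\otimes M^{\otimes p}.$$
The module $M^{\otimes p}$ has a trivial direct summand. So the conclusion of Proposition 6.2 for $X'$ implies the same conclusion for $X$. Thus
$$E_\infty^{pi,s}=H^i\big(Z_{A^p}(X)\big).$$

This spectral sequence comes from the graded foam complex, so it respects quantum gradings. Each Tate cohomology group of $Z_A(X^p)$ is therefore isomorphic to $KR(L;A^p)$, with its quantum grading.

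The other hypercohomology spectral sequence of the bounded complex $Z_A(X^p)$ has the same limit. Its $E_2$ page is $\widehat H^*(C_p;KR(\tilde L;A))$. ∎

## 7. HOMFLY-PT homology

Theorem B follows by dividing the first inequality of Theorem A by $N$ and applying the next proposition. Its proof adapts Rasmussen's spectral sequence [Ra] to characteristic $p$.

**Proposition 7.1.** *For a knot $K$, as $N\to\infty$,*
$$\dim KR_N(K;\mathbb F_p)=N\dim\overline H(K;\mathbb F_p)+O(1).$$

*Proof.* After stabilizing, write $K$ as the closure of a braid on $n$ strands with $p\nmid n$. Let $X$ be its Rouquier complex over $k[t_1,\dots,t_n]$.

Put $t=\sigma_n/n$. This variable splits off from all the bimodules, so the unreduced HOMFLY-PT homology [Kh, Kr] is
$$H\big(HH_*(X)\big)=\overline H(K)\otimes k[t]\otimes\Lambda[dt].\tag{11}$$
Since $K$ is a knot, every $t_i$ acts on (11) as $t$, and $h=\dim\overline H(K)$ is finite.

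In terms of the elementary and complete symmetric polynomials $\mathsf e_j$ and $\mathsf h_j$, put
$$\omega=\sum_it_i^N\,dt_i=\sum_j(-1)^{j-1}\mathsf h_{N+1-j}\,d\mathsf e_j.$$
Symmetric polynomials act centrally on Soergel bimodules. So $\omega$ acts on $HH_*(W)$ as a differential, naturally in $W$ and compatibly with the trace isomorphisms $HH_*(WW')\cong HH_*(W'W)$.

With the convention $t_{n+1}=0$, we have $\omega=\sum_i(t_i^N-t_{i+1}^N)\,d\sigma_i$. By (1), the complex $(HH_*(T_J),\omega)$ is the Koszul complex of the elements
$$t_i^N-t_{i+1}^N\ \ (i\notin J),\qquad (t_i^N-t_{i+1}^N)/\alpha_i\ \ (i\in J).$$
For $N\ge2$ these form a regular sequence. So the cohomology lies in Hochschild degree $n$ and has dimension $N^{n-|J|}(N-1)^{|J|}$.

Since $HH_n\cong\operatorname{Hom}(\mathbf 1,-)$, Proposition 3.3 applies after shifting degrees by $n$. It identifies the cohomology of $(HH_*(W),\omega)$ naturally with $Z_e(W)$. Inverting the $x_i$ does not affect this conclusion, because a graded module embeds in its localization and the $t_i$ act nilpotently on the result.

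The double complex $HH_*(X)$ therefore gives a spectral sequence from (11) to $KR_N(K)$, with $d_1=\omega$. Give $t_i$ and $dt_i$ degree 1. Then $d_r$ has degree $r(N+1)$.

Contraction with the vector field $\sum\partial/\partial t_i$ acts on (11) through the factor $\Lambda[dt]$. Its anticommutator with $\omega$ is $\sum t_i^N=nt^N$. So $E_2$ is a torsion $k[t]$-module.

The page $E_1$ is free of rank $2h$ over $k[t]$, with generators in degrees that do not depend on $N$. By graded Smith normal form, $(E_1,d_1)$ is a sum of $h$ complexes
$$k[t]\xrightarrow{\ t^m\ }k[t],\qquad m=N+O(1).$$
Hence $E_2$ has dimension $hN+O(1)$, and it occupies an interval of degrees of length $N+O(1)$. For large $N$, all $d_r$ with $r\ge2$ vanish for degree reasons. ∎
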